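\documentclass{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Res}{Res}
\newcommand{\Assoc}{\mathrm{Assoc}}
\newcommand{\grt}{\mathfrak{grt}}
\renewcommand{\t}{\mathfrak{t}}
\newcommand{\m}{\mathfrak{m}}
\renewcommand{\k}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\ser}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\dlog}{\,d\log}
\newcommand{\rat}{\mathrm{rat}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\begin{document}

\title{An explicit rational Drinfeld associator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
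We give a formula for a Drinfeld associator with rational coefficients. It is obtained by iterating one substitution operator on power series in three non-commuting variables, starting from the series $1$. The iterates converge $2$-adically, and their limit is rational. For the proof, we identify the result with the associator fixed by a suitable element of $\Gal(\bar\Q/\Q)$. Varying the starting point, we obtain a parametrization of all Drinfeld associators, and formulas for free generators of the Grothendieck--Teichm\"uller Lie algebra over $\Q$.
\end{abstract}

\maketitle

\section{Introduction}

A Drinfeld associator is a group-like series $\Phi(x,y)$ which solves the pentagon and hexagon equations of \cite{Dr}. It is the common input of the universal knot invariant \cite{LM}, of the quantization of Lie bialgebras \cite{EK}, and of solutions of the Kashiwara--Vergne problem \cite{AT}. The associators for which formulas are available come from analysis. The coefficients of the Knizhnik--Zamolodchikov associator are multiple zeta values. The associator of \cite{AT2} is made of configuration space integrals, and a conjecture on multiple zeta values implies that it is not rational \cite{Fe}.

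Drinfeld showed that associators with rational coefficients exist. One finds them degree by degree, by choosing at each step a solution of a linear system which is known to be consistent \cite{Dr,BN}. Alekseev, Podkopaeva and \v Severa \cite{APS} bounded the denominators needed in this process. They singled out the construction of an explicit example as a major open problem.

In this paper we give such an example, in the form of a limit. Let $\partial$ and $D$ be the derivations of $\Q\ser{a,b,c}$ defined by
\begin{equation}\label{derivations}
\begin{aligned}
\partial a&=0, &\qquad \partial b&=[b,a], &\qquad \partial c&=[b,c],\\
Da&=0, & Db&=[b,c], & Dc&=[c,b],
\end{aligned}
\end{equation}
and let $a,b,c$ act on this algebra by left multiplication. For a series $H(a,b,c)$ with constant term $1$, put
\begin{equation}\label{PhiH}
\Phi_H(x,y)=H(2y,-x-y,-x-y)^{-1}\,H(2x,-x-y,-x-y)
\end{equation}
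and
$$
T(H)=H(2\partial+a-b,\ D,\ D+b+c)\Big(e^{(a+b)/4}\,\Phi_H(a,-a-b)\,e^{-a/4}\Big).
$$
In the last formula, an operator is applied to the series in large parentheses.

Our main result is Theorem \ref{maintheorem}. It states that
\begin{equation}\label{formula}
\Phi_\rat=\lim_{k\to\infty}\Phi_{T^k(1)}
\end{equation}
exists in the $2$-adic topology, has rational coefficients, and is a Drinfeld associator. For instance, the coefficient of $xy$ in the $k$-th approximation is $-(1+4+\dots+4^{k-1})/8$, and it tends to $1/24$. The first terms are
$$
\Phi_\rat=1+\frac1{24}[x,y]+\frac1{24}[x+y,[x,y]]+\cdots .
$$
Formula \eqref{formula} involves no choices, and the pentagon and hexagon equations do not appear in it. It is not a finite sum. In each degree, the limit of $T^k(1)$ is a geometric series in an explicit integer matrix $L$, and it can also be written with $(1-L)^{-1}$.

The proof has three steps. First, $T$ does not change $H(a,0,c)$, and it contracts all the other coefficients $2$-adically. Second, every element $\sigma\in\Gal(\bar\Q/\Q(i))$ with non-trivial $2$-adic cyclotomic character defines a fixed point $H_\sigma$ of $T$, and $\Phi_{H_\sigma}$ is the $2$-adic associator attached to $\sigma$ in \cite{APS}. Third, Kummer theory shows that $\sigma$ can be chosen with $H_\sigma(a,0,c)=1$.

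The starting point $1$ can be replaced by any group-like series $A(a,c)$ with $A(a,0)=1$, and the limit is again an associator (Theorem \ref{general}). As an application, we obtain explicit rational elements of the Grothendieck--Teichm\"uller Lie algebra $\grt$ in every odd degree $n\geq3$. By the recently proved Deligne--Drinfeld conjecture \cite{OA,Wi}, they generate $\grt$ freely (Theorem \ref{generators}). With the same input, we show that every associator over a field of characteristic zero comes from some $A$ (Theorem \ref{all}). Only these two theorems use \cite{OA,Wi}.

The construction owes two ideas to earlier work. Deligne \cite{De2} proved that the motivic iterated integrals from $0$ to $i$ on $\mathbb P^1\setminus\{0,1,\infty\}$, together with $2\pi i$, give a basis of the mixed Tate periods over $\Z[i,1/2]$. This is the reason for the normalization $H(a,0,c)=1$, and it already implies that an associator with this normalization exists. Hirose and Sato \cite{HS} used the family of configurations $\{0,\infty,1,q,q^{-1}\}$ and a $2$-adic argument to reduce alternating multiple zeta values to a basis. Our operator comes from the same family, followed up to $q=i$. What we add is a single closed equation, which is a contraction and whose initial data are unconstrained.

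There are several other related results. Distinguished rational associators can be specified through a basis of motivic multiple zeta values \cite{Br1} or through orthogonality conditions \cite{Do}, but computing them requires the relations among these values. Explicit rational solutions of the double shuffle equations are known if poles are allowed \cite{Ec,Br2}. Willwacher \cite{Wi} gives explicit generators of $\grt$ in characteristic two. Markarian \cite{Ma} reconstructs a cyclotomic associator of level two from a series in two letters, which is required to come from such an associator.

In the Appendix we find the coefficients of $x^{n-1}y$ in $\Phi_\rat$ in closed form.

\section{The fixed point equation}

\subsection{Drinfeld associators}
Let $\k$ be a field of characteristic zero. We write $S_n$ for the degree $n$ component of a non-commutative series $S$. Let $\t_4$ be the Lie algebra with generators $t_{jk}=t_{kj}$, for distinct $j,k\in\{1,2,3,4\}$, and relations $[t_{jk},t_{jl}+t_{kl}]=0$ and $[t_{jk},t_{lm}]=0$ for distinct indices. For $\mu\in\k$, the set $\Assoc_\mu(\k)$ consists of the group-like series $\Phi\in\k\ser{x,y}$ such that
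\begin{gather*}
\Phi(x,y)\Phi(y,x)=1,\\
e^{\mu x/2}\Phi(z,x)e^{\mu z/2}\Phi(y,z)e^{\mu y/2}\Phi(x,y)=1\qquad(x+y+z=0),
\end{gather*}
and
\begin{multline*}
\Phi(t_{12},t_{23}+t_{24})\,\Phi(t_{13}+t_{23},t_{34})\\
=\Phi(t_{23},t_{34})\,\Phi(t_{12}+t_{13},t_{24}+t_{34})\,\Phi(t_{12},t_{23}).
\end{multline*}

The graded space $\grt(\k)$ consists of the Lie polynomials which satisfy the linearizations of these equations at $\mu=0$, $\Phi=1$. If two elements of $\Assoc_\mu(\k)$ agree in degrees less than $n$, their difference in degree $n$ lies in $\grt(\k)$. The Lie bracket of $\grt(\k)$ is
\begin{equation}\label{ihara}
\{\psi,\psi'\}=[\psi,\psi']+d_\psi\psi'-d_{\psi'}\psi ,
\end{equation}
where $d_\psi$ is the derivation with $d_\psi x=0$ and $d_\psi y=[y,\psi]$.

\subsection{The operator $T_\mu$}
Consider the derivations \eqref{derivations} of $\k\ser{a,b,c}$, and put
$$
E=2\partial+a-b .
$$
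The operators $E$, $D$ and $D+b+c$ raise the degree by one, so they can be substituted into any power series. For $\mu\in\k$ and a series $H$ with $H(a,0,0)=1$, we define
\begin{equation}\label{T}
T_\mu(H)=H(E,D,D+b+c)\Big(e^{\mu(a+b)/4}\,\Phi_H(a,-a-b)\,e^{-\mu a/4}\Big).
\end{equation}
Thus $T=T_1$. By \eqref{PhiH},
\begin{equation}\label{Phiab}
\Phi_H(a,-a-b)=H(-2a-2b,b,b)^{-1}H(2a,b,b).
\end{equation}
Collecting the terms of degree $n$, we get
\begin{equation}\label{Tn}
T_\mu(H)_n=L(H_n)+Q_n(\mu,H_1,\dots,H_{n-1}).
\end{equation}
Here $Q_n$ is a polynomial map with rational coefficients, and $L$ is the linear operator
$$
L(h)=h(E,D,D+b+c)(1)+h(2a,b,b)-h(-2a-2b,b,b).
$$
In the basis of words, $L$ has integer entries. Let $M_n$ be the $\Z$-module spanned by the words of length $n$ which contain the letter $b$.

\begin{proposition}\label{contraction}
We have
\begin{equation}\label{invariant}
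T_\mu(H)(a,0,c)=H(a,0,c).
\end{equation}
Furthermore, $L(M_n)\subset M_n$ and $L^n(M_n)\subset 2M_n$.
\end{proposition}

\begin{proof}
The derivations $\partial$ and $D$ take values in the ideal generated by $b$. Modulo this ideal, the operators $E,D,D+b+c$ become $a,0,c$. The series in large parentheses in \eqref{T} becomes $1$, by \eqref{Phiab} and $H(a,0,0)=1$. This proves \eqref{invariant}. In the same way,
\begin{equation}\label{Lb}
L(h)(a,0,c)=h(a,0,c)+h(2a,0,0)-h(-2a,0,0),
\end{equation}
and hence $L(M_n)\subset M_n$.

Put $r=b+c$, and use $a,b,r$ as free generators. The module $M_n$ is spanned by the words in these generators which contain $b$. Modulo $2$, the last two terms of $L(h)$ cancel, and $L$ is given by the substitution
$$
a\mapsto a+b,\qquad b\mapsto D,\qquad r\mapsto r,
$$
followed by evaluation at $1$. We have
$$
Da=0,\qquad Db=[b,r],\qquad Dr=0 .
$$
So $D$ raises the number of letters $r$ by one. Multiplication by $r$ does the same, and multiplication by $a+b$ does not change this number. Therefore, modulo $2$, the operator $L$ takes a word with $j$ letters $r$ and $l\geq1$ letters $b$ to a sum of words with $j+l$ letters $r$. A word in $M_n$ has at most $n-1$ letters $r$. Hence $L^n$ vanishes on $M_n/2M_n$.
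\end{proof}

In particular, the determinant of $1-L$ on $M_n$ is an odd integer. So $1-L$ is invertible on $\k\otimes M_n$, and on $\Q_2\otimes M_n$ its inverse is the convergent series $\sum_k L^k$.

\begin{theorem}\label{fixed}
Let $\mu\in\k$, and let $A\in\k\ser{a,c}$ satisfy $A(a,0)=1$. There is a unique series $H=H^{\mu,A}$ such that
$$
T_\mu(H)=H,\qquad H(a,0,c)=A(a,c).
$$
The coefficients of $H_n$ are polynomials over $\Q$ in $\mu$ and the coefficients of $A_1,\dots,A_n$. If $\k\subset\Q_2$, then $T_\mu^k(A)$ converges to $H$ coefficientwise in the $2$-adic topology.
\end{theorem}

\begin{proof}
Write $H_n=A_n+h_n$ with $h_n\in\k\otimes M_n$. By \eqref{Tn},
$$
T_\mu(H)_n=A_n+L(h_n)+R_n,\qquad R_n=L(A_n)-A_n+Q_n(\mu,H_1,\dots,H_{n-1}).
$$
Equation \eqref{invariant} shows that $R_n\in\k\otimes M_n$. The fixed point equation is therefore equivalent to the recursion
\begin{equation}\label{recursion}
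h_n=(1-L)^{-1}R_n .
\end{equation}
This gives existence, uniqueness and polynomiality.

Let $\k\subset\Q_2$, and let $\varepsilon^{(k)}$ be the degree $n$ component of $T_\mu^k(A)-H$. It lies in $\Q_2\otimes M_n$, by \eqref{invariant}. Assume that convergence holds in degrees less than $n$. Then $\varepsilon^{(k+1)}=L\varepsilon^{(k)}+\rho^{(k)}$, where $\rho^{(k)}\to0$ in $\Q_2\otimes M_n$ by continuity of $Q_n$. Thus
$$
\varepsilon^{(k)}=L^k\varepsilon^{(0)}+\sum_{j<k}L^{k-1-j}\rho^{(j)} .
$$
Since $L^k\to0$ and the norm is ultrametric, $\varepsilon^{(k)}\to0$.
\end{proof}

We denote by $\Phi^{\mu,A}$ the series \eqref{PhiH} for $H=H^{\mu,A}$. The construction is homogeneous: if $A'(a,c)=A(\mu a,\mu c)$, then
\begin{equation}\label{homogeneous}
H^{\mu,A'}(a,b,c)=H^{1,A}(\mu a,\mu b,\mu c).
\end{equation}
Also, $H^{0,1}=1$.

Let $\alpha(a,c)$ be a homogeneous polynomial of degree $n$ with $\alpha(a,0)=0$. By \eqref{Lb}, we have $L\alpha-\alpha\in\k\otimes M_n$. Put
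\begin{gather}
\hat\alpha=\alpha+(1-L)^{-1}(L\alpha-\alpha),\notag\\
\Lambda(\alpha)=\hat\alpha(2x,-x-y,-x-y)-\hat\alpha(2y,-x-y,-x-y).\label{Lambda}
\end{gather}
The linear map $\Lambda$ is defined over $\Q$. For $\k\subset\Q_2$, we have $\hat\alpha=\lim_k L^k\alpha$.

\begin{proposition}\label{variation}
If $A'-A=\alpha$ modulo degrees greater than $n$, then
$$
H^{\mu,A'}-H^{\mu,A}=\hat\alpha,\qquad \Phi^{\mu,A'}-\Phi^{\mu,A}=\Lambda(\alpha)
$$
modulo degrees greater than $n$.
\end{proposition}

\begin{proof}
The two fixed points agree in degrees less than $n$, so the two values of $R_n$ differ by $L\alpha-\alpha$. Now use \eqref{recursion} and \eqref{PhiH}.
\end{proof}

\section{$2$-adic associators}

\subsection{The holonomy defined by a Galois element}
Put $K=\Q(i)\subset\C$ and $G=\Gal(\bar\Q/K)$, and let $\chi:G\to1+4\Z_2$ be the cyclotomic character.

Let $V$ be the complement in an affine space of finitely many absolutely irreducible hypersurfaces $\{g_j=0\}$ defined over $K$. As base points we allow $K$-points and tangential base points defined over $K$. On a curve, a tangential base point is given by a local parameter at a puncture, and it depends only on the leading term of this parameter. The group $G$ acts on the pro-$2$ completion of the fundamental groupoid of $V(\C)$ with these base points. Paths are composed from right to left.

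We use three standard kinds of $G$-equivariant morphisms of such groupoids (see \cite[\S15]{De1} and \cite{Ih}).
\begin{itemize}
\item[(a)] Morphisms induced by maps of varieties over $K$.
\item[(b)] The morphism from the punctured tangent line at a puncture of a curve to this curve.
\item[(c)] Let $C$ be a smooth curve in the boundary of a surface $V$, with its intersections with the rest of the boundary removed. Let $\epsilon$ be a function over $K$ which is a local equation of $C$ at all its points. Then there is a morphism from $C$ to $V$, which pushes paths to a level curve where $\epsilon$ is small and positive.
\end{itemize}
Algebraically, (c) is described as follows. After extracting a root of $\epsilon$, a finite \'etale cover of $V$ extends over $C$ by Abhyankar's lemma, and one restricts it to $C$.

The induced maps on homology are computed by residues. Let $e_j\in H_1(V,\Q_2)$ be the class of a positive loop around $\{g_j=0\}$, and put $\Omega=\sum_j e_j\dlog g_j$. Under a map from a curve to $V$, the loop around a puncture goes to the residue of the pull-back of $\Omega$ at this puncture. In case (c), the pull-back is replaced by the restriction of $\Omega-(\Res_C\Omega)\dlog\epsilon$ to $C$.

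For two base points, consider the $\Q_2$-span of the paths between them, completed with respect to the augmentation filtration. Its completed associated graded space does not depend on the base points. It is a Hopf algebra $U(V)$ generated by $H_1(V,\Q_2)$. For a punctured line, $U(V)$ is the algebra of power series in the $e_j$. For the configuration space of four points of $\A^1$, it is the completed enveloping algebra of $\t_4$ \cite{Ko}.

Now fix $\sigma\in G$ with $\lambda=\chi(\sigma)\neq1$. It acts on the degree $n$ part of $U(V)$ by $\lambda^n$, and these numbers are distinct. Hence there is a unique filtered isomorphism $Z_\sigma$ from the completed span of paths to $U(V)$ which is the identity on the associated graded space and commutes with $\sigma$. This is the device used with a Frobenius element in \cite{Be}. The composition of paths, the coproduct, and the morphisms (a)--(c) commute with $\sigma$, so they are all compatible with $Z_\sigma$. In particular, $Z_\sigma$ takes every path to a group-like element, which we call its \emph{holonomy}.

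Here are three examples on $\Gm$, where $U(\Gm)=\Q_2[[x]]$. The real path from the tangential base point at $0$, given by the coordinate, to the point $1$ is fixed by $G$, so its holonomy is $1$. A positive loop has holonomy $e^x$. A positive quarter turn has holonomy $e^{x/4}$, because the fourth power map takes it to a loop.

Next, let $V=\A^1\setminus\{0,1\}$, and let $x,y$ be the classes of the loops around $0,1$. Let $p$ be the real path from the tangential base point $\overrightarrow{01}$ to $\overrightarrow{10}$. The pro-$2$ fundamental group $F$ at $\overrightarrow{01}$ is free on the small loop $X$ around $0$ and the loop $Y$ which follows $p$, circles $1$, and returns. For $\tau\in G$, define $f_\tau\in F$ by $\tau(p)=pf_\tau$. Then $f_\tau$ lies in the closed commutator subgroup,
\begin{equation}\label{action}
\tau(X)=X^{\chi(\tau)},\qquad \tau(Y)=f_\tau^{-1}Y^{\chi(\tau)}f_\tau,
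\end{equation}
and the pair $(\chi(\tau),f_\tau)$ belongs to the pro-$2$ Grothendieck--Teichm\"uller group ${\rm GT}_2$ \cite{Dr,Ih}.

Put $\Phi_\sigma=Z_\sigma(p)$. We have $Z_\sigma(X)=e^x$ and $Z_\sigma(Y)=\Phi_\sigma^{-1}e^y\Phi_\sigma$. Applying $Z_\sigma$ to $\sigma(p)=pf_\sigma$, we get
\begin{equation}\label{Phisigma}
\Phi_\sigma(\lambda x,\lambda y)=\Phi_\sigma\cdot f_\sigma\big(e^x,\Phi_\sigma^{-1}e^y\Phi_\sigma\big).
\end{equation}
We need the following result, which is contained in Theorems 3.1 and 3.4 of \cite{APS}.

\begin{theorem}\label{APS}
Let $(\lambda,f_\sigma)\in{\rm GT}_2$, with $\lambda$ not a root of unity. The unique solution of \eqref{Phisigma} with constant term $1$ belongs to $\Assoc_1(\Q_2)$. If $\lambda\in5+8\Z_2$, then its coefficients of degree $n$ have $2$-adic valuation at least $-n-v_2(n!)$.
\end{theorem}

\subsection{The series $H_\sigma$}
Consider the curve $\A^1\setminus\{0,i,-i\}$ with coordinate $t$, and let $a,b,c$ be the classes of the loops around $0,i,-i$. We denote by $H_\sigma(a,b,c)$ the holonomy of the real path from the tangential base point at $0$, given by $t$, to the point $1$. Mapping the curve to $\Gm$, we see that $H_\sigma(a,0,0)=1$.

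\begin{proposition}\label{PhiHsigma}
We have $\Phi_{H_\sigma}=\Phi_\sigma$.
\end{proposition}

\begin{proof}
On the curve $\A^1\setminus\{0,-1\}$ with coordinate $v$, let $x$, $w$ and $y=-x-w$ be the classes of the loops around $0$, $-1$ and $\infty$. The map $v=t^2$ sends $(a,b,c)$ to $(2x,w,w)$. So the real path from $0$ to $1$ has holonomy $H_\sigma(2x,w,w)$. The involution $v\mapsto1/v$ exchanges $x$ and $y$, so the real path from $\infty$ to $1$ has holonomy $H_\sigma(2y,w,w)$. Hence the positive real axis, with the tangential base points given by $v$ and $1/v$, has holonomy $\Phi_{H_\sigma}(x,y)$. The isomorphism $v\mapsto v/(1+v)$ takes this path to $p$.
\end{proof}

\begin{theorem}\label{key}
The series $H_\sigma$ is a fixed point of $T$.
\end{theorem}

\begin{proof}
We write $H=H_\sigma$. First we define an action of $\t_4$ on $\Q_2\ser{a,b,c}$. The elements
$$
a=t_{14},\qquad b=t_{24},\qquad c=t_{34}
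$$
freely generate an ideal of $\t_4$. The quotient of $\t_4$ by the central element $\sum_{j<k}t_{jk}$ is the semi-direct sum of this ideal and the free Lie algebra on $t_{12}+t_{24}$ and $t_{23}$. By the defining relations, these two elements act on the ideal by the derivations $\partial$ and $D$ of \eqref{derivations}. We thus obtain a representation in which $a,b,c$ act by left multiplication and
$$
t_{12}=\partial-b,\qquad t_{23}=D,\qquad t_{13}=-\partial-D-a-c .
$$

Let $V$ be the set of points $(s,t)\in\A^2$ with
$$
s\,t\,(t-is)(st+i)(s^2+1)\neq0 .
$$
We map it to the configuration space of four points by
$$
(z_1,z_2,z_3,z_4)=(0,\ is,\ -i/s,\ t).
$$
In the above representation, the pull-back of $\sum_{j<k}t_{jk}\dlog(z_j-z_k)$ is
$$
\Omega=a\dlog t+b\dlog(t-is)+c\dlog(st+i)+E\dlog s+D\dlog(s^2+1).
$$
Indeed, the coefficient of $d\log s$ is $t_{12}-t_{13}-t_{23}-t_{34}=2\partial+a-b$.

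The real region $0<s\leq1$, $0<t\leq1$ is a contractible subset of $V(\C)$. Blow up the origin, and let $u=t/s$ be the coordinate on the exceptional curve. The closure of the region becomes a pentagon. Two of its sides lie on curves in $V$. The other three lie in the boundary, and we apply (c) to them, with $\epsilon=t$ on $t=0$ and $\epsilon=s$ on the remaining two. Adjacent sides have the same base point at their common corner. At the two corners on the exceptional curve, this holds because the parameters used by either side generate the group of all monomials in $s$ and $t$.

We orient each side in the direction of increasing coordinate. The forms induced by $\Omega$ and the holonomies are as follows:
$$
\begin{array}{l|l|l}
\text{side}&\text{form}&\text{holonomy}\\ \hline
t=0 & (E+b)\dfrac{ds}{s}+D\dfrac{ds}{s-i}+D\dfrac{ds}{s+i} & H(2\partial+a,D,D)\rule{0pt}{17pt}\\[8pt]
s=1 & a\dfrac{dt}{t}+b\dfrac{dt}{t-i}+c\dfrac{dt}{t+i} & H(a,b,c)\\[8pt]
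\text{exceptional} & a\dfrac{du}{u}+b\dfrac{du}{u-i} & \Theta(a,b)\\[8pt]
s=0 & (a+b)\dfrac{dt}{t} & 1\\[8pt]
t=1 & E\dfrac{ds}{s}+D\dfrac{ds}{s-i}+(D+b+c)\dfrac{ds}{s+i} & H(E,D,D+b+c)
\end{array}
$$
Here $\Theta$ is the holonomy of the positive real axis in $\A^1\setminus\{0,i\}$, with the tangential base points given by $u$ and $1/u$.

The first two sides form a path from the corner $s=u=0$ to the point $(1,1)$. The last three sides form a homotopic path. Hence we have an equality of operators
$$
H(a,b,c)\,H(2\partial+a,D,D)=H(E,D,D+b+c)\,\Theta(a,b).
$$
We apply it to $1$. Since $\partial$ and $D$ annihilate the powers of $a$,
$$
H(2\partial+a,D,D)(1)=H(a,0,0)=1 .
$$
Thus $H=H(E,D,D+b+c)(\Theta)$.

It remains to find $\Theta$. In the coordinate $v=iu$, the curve is $\A^1\setminus\{0,-1\}$, and the path is the positive imaginary axis. It is homotopic to a clockwise quarter turn near $0$, followed by the positive real axis, followed by a counterclockwise quarter turn on a large circle. By the proof of Proposition \ref{PhiHsigma},
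$$
\Theta=e^{(a+b)/4}\,\Phi_H(a,-a-b)\,e^{-a/4}.
$$
Therefore $H=T(H)$.
\end{proof}

Put $A_\sigma(a,c)=H_\sigma(a,0,c)$. Theorems \ref{fixed} and \ref{key} and Proposition \ref{PhiHsigma} give
\begin{equation}\label{identification}
H_\sigma=H^{1,A_\sigma},\qquad \Phi_\sigma=\Phi^{1,A_\sigma}.
\end{equation}

\subsection{The Galois orbit of the path to $i$}
Let $\delta$ be the path in $\A^1\setminus\{0,1\}$ which starts at $\overrightarrow{01}$, makes a positive quarter turn, and follows the imaginary axis to the point $i$. For $\tau\in G$, define $\kappa_\tau\in F$ by $\tau(\delta)=\delta\kappa_\tau$. Then
$$
\kappa_{\tau\tau'}=\kappa_\tau\,\tau(\kappa_{\tau'}).
$$
Multiplication by $i$ maps $\A^1\setminus\{0,-i\}$ onto $\A^1\setminus\{0,1\}$. Hence the holonomy of $\delta$ is
$$
W_\sigma(x,y)=A_\sigma(x,y)\,e^{x/4}.
$$
As in \eqref{Phisigma}, it satisfies
\begin{equation}\label{Wsigma}
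W_\sigma(\lambda x,\lambda y)=W_\sigma\cdot\kappa_\sigma\big(e^x,\Phi_\sigma^{-1}e^y\Phi_\sigma\big).
\end{equation}

The next statement is an \'etale counterpart of Deligne's theorem \cite{De2}.

\begin{proposition}\label{onto}
The map $\kappa:G\to F$ is surjective. The exponent of $X$ in the abelianization of $\kappa_\tau$ is $(\chi(\tau)-1)/4$.
\end{proposition}

\begin{proof}
The fourth power map to $\Gm$ takes $\delta$ to a positive loop, which $\tau$ raises to the power $\chi(\tau)$. This gives the exponent of $X$.

The double covers $\sqrt z$ and $\sqrt{1-z}$ show that, modulo $2$, the exponents of $X$ and $Y$ in $\kappa_\tau$ are the Kummer characters of $i$ and $1-i$. These two numbers are independent modulo squares in $K$. Let $\m$ be the augmentation ideal of
$$
\F_2[[F]]=\F_2\ser{X-1,\,Y-1}.
$$
We conclude that the elements $\kappa_\tau-1$ span $\m/\m^2$.

Since $\chi(\tau)\equiv1$ modulo $4$ and $f_\tau\equiv1$ modulo $\m^2$, formula \eqref{action} shows that $\tau$ fixes $X$ and $Y$ modulo $\m^3$. Hence $\tau(v)\equiv v$ modulo $\m^{n+2}$ for $v\in\m^n$. Consider the linear action $\tau*v=\kappa_\tau\,\tau(v)$ of $G$. It satisfies
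$$
\tau*v-v\equiv(\kappa_\tau-1)\,v \pmod{\m^{n+2}}\qquad(v\in\m^n).
$$
Let $P$ be the linear span of the elements $\kappa_\tau=\tau*1$. It contains $1$ and is stable under this action. By induction on $n$, the last formula shows that $P\cap\m^n$ maps onto $\m^n/\m^{n+1}$. So $P$ is dense in $\F_2[[F]]$.

It follows that the elements $\kappa_\tau$ span the group algebra of every finite continuous quotient of $F$. Hence they map onto every such quotient. Since $G$ is compact, $\kappa$ is surjective.
\end{proof}

\section{Rational associators}

\subsection{The associator $\Phi_\rat$}
We can now prove the main result.

\begin{theorem}\label{maintheorem}
The sequence $T^k(1)$ converges $2$-adically to a series $H$ with rational coefficients, and $\Phi_\rat=\Phi_H$ belongs to $\Assoc_1(\Q)$. Moreover, $\Phi_\rat=\Phi_\sigma$ for an element $\sigma\in G$ with $\chi(\sigma)=5$.
\end{theorem}

\begin{proof}
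By Theorem \ref{fixed}, the limit exists, is equal to $H^{1,1}$, and has rational coefficients. By Proposition \ref{onto}, there is $\sigma\in G$ with $\kappa_\sigma=X$, and it has $\chi(\sigma)=5$. Equation \eqref{Wsigma} becomes
$$
W_\sigma(5x,5y)=W_\sigma(x,y)\,e^x .
$$
Since $5^n\neq1$ for $n\geq1$, this equation has only one solution with constant term $1$, namely $e^{x/4}$. Thus $A_\sigma=1$. By \eqref{identification}, we have $\Phi_H=\Phi_\sigma$, and this is an associator by Theorem \ref{APS}.
\end{proof}

\begin{remark}
The first steps of the recursion \eqref{recursion} give
$$
\log H=\frac14\,b-\frac1{96}[a,b]+\frac5{96}[b,c]+\cdots .
$$
\end{remark}

\begin{remark}
Equation \eqref{Phisigma} can be solved for $f_\sigma(e^x,e^y)$ degree by degree. So Theorem \ref{maintheorem} also gives a formula for the action of one Galois element with cyclotomic character $5$ on the pro-$2$ fundamental group of $\mathbb P^1\setminus\{0,1,\infty\}$. The series $f_\sigma(e^x,e^y)$ has rational coefficients.
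\end{remark}

\begin{remark}
By Theorem \ref{APS}, the associator $\Phi_\rat$ satisfies the denominator estimate of \cite{APS} at the prime $2$. It is not natural in the sense of that paper. Indeed, by \eqref{bernoulli}, the prime $17$ occurs in the denominator of a coefficient of degree $9$. We do not know an explicit natural associator, or a formula for a rational associator as a finite sum with no matrix inversion. The limit \eqref{formula} does not exist in the real topology.
\end{remark}

\subsection{Other starting points}
Call a series $A(a,c)$ \emph{admissible} if it is group-like and $A(a,0)=1$. The logarithm of such a series is an arbitrary Lie series with no term in $a$ alone. Admissible series modulo degrees greater than $N$ form a unipotent algebraic group $\mathcal N$ over $\Q$.

\begin{proposition}\label{dense}
For every $N$, the series $A_\sigma$ with $\chi(\sigma)=5$ are Zariski dense in $\mathcal N$ over $\Q_2$.
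\end{proposition}

\begin{proof}
We work modulo degrees greater than $N$, and rename $a,c$ as $x,y$. Let $S\subset\mathcal N$ be the Zariski closure in question. For $A\in\mathcal N$, put $W=Ae^{x/4}$ and $\Phi=\Phi^{1,A}$, and define a series $g_A$ by
$$
g_A(x,\Phi^{-1}y\,\Phi)=W(x,y)^{-1}\,W(5x,5y).
$$
This can be solved degree by degree, so $A\mapsto g_A$ is a polynomial map. By \eqref{identification} and \eqref{Wsigma}, it takes $A_\sigma$ to $\kappa_\sigma(e^x,e^y)$.

Let $F_0\subset F$ be the subgroup of elements in which $X$ has exponent zero. By Proposition \ref{onto}, the elements $\kappa_\sigma$ with $\chi(\sigma)=5$ fill the coset $XF_0$. Under $X\mapsto e^x$, $Y\mapsto e^y$, the group $F$ is Zariski dense in the group of all group-like series. The closure of $F_0$ is then a normal subgroup contained in $\mathcal N$ and containing $e^y$, so it is $\mathcal N$. Thus the image of $S$ under $A\mapsto g_A$ is dense in $e^x\mathcal N$. Hence $\dim S\geq\dim\mathcal N$, and $S=\mathcal N$.
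\end{proof}

\begin{theorem}\label{general}
For every $\mu\in\k$ and every admissible $A\in\k\ser{a,c}$, the series $H^{\mu,A}$ is group-like, and $\Phi^{\mu,A}\in\Assoc_\mu(\k)$.
\end{theorem}

\begin{proof}
By Theorem \ref{fixed}, in each degree these assertions are polynomial identities over $\Q$ in $\mu$ and the coefficients of $A$. They hold for $\mu=1$ and $A=A_\sigma$, by \eqref{identification} and Theorem \ref{APS}. By Proposition \ref{dense}, they hold for $\mu=1$ and all admissible $A$. By \eqref{homogeneous}, they hold for all $\mu\neq0$, and therefore also for $\mu=0$.
\end{proof}

\section{The Grothendieck--Teichm\"uller Lie algebra}

We call a homogeneous Lie polynomial $\alpha(a,c)$ admissible if $\alpha(a,0)=0$. Apply Theorem \ref{general} with $\mu=0$ to $A=1$ and $A=e^\alpha$. By Proposition \ref{variation}, we get
\begin{equation}\label{ingrt}
\Lambda(\alpha)\in\grt(\k).
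\end{equation}

We shall use the Deligne--Drinfeld conjecture, which was proved in \cite{OA}; see \cite{Wi} for a simplified proof and \cite{Br1} for the earlier lower bound. It states that $\grt(\k)$ is a free Lie algebra with one generator in each odd degree $n\geq3$. As generators, one may take any homogeneous elements of these degrees in which the word $x^{n-1}y$ has a non-zero coefficient.

\begin{theorem}\label{generators}
For odd $n\geq3$, the $2$-adic limit $h^{(n)}=\lim_k L^k(\ad_a^{n-1}c)$ has rational coefficients. The polynomials
$$
\psi_n=\frac{1-2^{n-1}}{2^{2n-1}}\Big(h^{(n)}(2x,-x-y,-x-y)-h^{(n)}(2y,-x-y,-x-y)\Big)
$$
belong to $\grt(\Q)$ and generate it freely. The coefficient of $x^{n-1}y$ in $\psi_n$ is $1$.
\end{theorem}

\begin{proof}
By \eqref{Lambda}, the expression in parentheses is $\Lambda(\ad_a^{n-1}c)$. It is rational, and it lies in $\grt$ by \eqref{ingrt}. The coefficient of $x^{n-1}y$ is computed in Proposition \ref{values}. Freeness and generation follow from the theorem quoted above.
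\end{proof}

\begin{proposition}\label{subalgebra}
The span of the elements $\Lambda(\alpha)$, for admissible $\alpha$, is a Lie subalgebra of $\grt(\k)$.
\end{proposition}

\begin{proof}
Since $\Lambda$ is defined over $\Q$, we may assume $\k=\Q_2$. We expand elements of $F$ by $X=e^x$, $Y=e^y$, and identify $a,c$ with $x,y$. Let $G_n$ be the set of $\tau\in G$ such that $\chi(\tau)=1$ and $\kappa_\tau-1$ has no terms of degree less than $n$. For $\tau\in G_n$, let $\alpha_\tau$ be the degree $n$ component of $\kappa_\tau$. By Proposition \ref{onto}, the $\alpha_\tau$ span the admissible Lie polynomials of degree $n$. We claim that
\begin{equation}\label{ftau}
f_\tau=1+\Lambda(\alpha_\tau)+(\text{terms of degree}>n).
\end{equation}

Let $j\leq n$ be the largest integer such that $f_\tau-1$ has no terms of degree less than $j$. Let $\psi$ and $\alpha$ be the degree $j$ components of $f_\tau$ and $\kappa_\tau$. Take $\sigma$ with $\chi(\sigma)=5$. Modulo degrees greater than $j$,
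$$
f_{\sigma\tau}=f_\sigma\,\sigma(f_\tau)\equiv f_\sigma+5^j\psi,\qquad
\kappa_{\sigma\tau}=\kappa_\sigma\,\sigma(\kappa_\tau)\equiv\kappa_\sigma+5^j\alpha .
$$
Solving \eqref{Phisigma} and \eqref{Wsigma} degree by degree, we obtain, to the same order,
$$
\Phi_{\sigma\tau}-\Phi_\sigma\equiv\frac{5^j}{5^j-1}\,\psi,\qquad
A_{\sigma\tau}-A_\sigma\equiv\frac{5^j}{5^j-1}\,\alpha .
$$
By \eqref{identification} and Proposition \ref{variation}, we have $\psi=\Lambda(\alpha)$. If $j<n$, then $\alpha=0$ and so $\psi=0$, which contradicts the choice of $j$. This proves \eqref{ftau}.

Let $\tau\in G_n$ and $\psi=\Lambda(\alpha_\tau)$. By \eqref{action} and \eqref{ftau}, the operator $\tau-1$ raises the augmentation filtration by $n$ on the spans of $F$, $pF$ and $\delta F$. On the span of $pF$, its leading term is $v\mapsto\psi v+d_\psi v$. Take also $\tau'\in G_{n'}$, with $\psi'=\Lambda(\alpha_{\tau'})$, and let $\tau''=\tau\tau'\tau^{-1}\tau'^{-1}$. Then $\tau''-1$ raises the filtration by $n+n'$, and its leading term is the commutator of the two leading terms. Evaluating on $\delta$, we get $\tau''\in G_{n+n'}$. Evaluating on $p$, we see that the component of degree $n+n'$ of $f_{\tau''}$ is the bracket \eqref{ihara}. By \eqref{ftau}, we have $\{\psi,\psi'\}=\Lambda(\alpha_{\tau''})$.
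\end{proof}

\begin{theorem}\label{all}
For every $\mu\in\k$, the map $A\mapsto\Phi^{\mu,A}$ from admissible series over $\k$ to $\Assoc_\mu(\k)$ is surjective. Equivalently, $\Phi$ belongs to $\Assoc_\mu(\k)$ if and only if $\Phi=\Phi_H$ for a group-like series $H$ with $H(a,0,0)=1$ and $T_\mu(H)=H$.
\end{theorem}

\begin{proof}
By Theorem \ref{generators} and Proposition \ref{subalgebra}, every homogeneous element of $\grt(\k)$ is of the form $\Lambda(\alpha)$ with $\alpha$ admissible. Let $\Phi\in\Assoc_\mu(\k)$, and suppose that $\Phi^{\mu,A}$ agrees with $\Phi$ in degrees less than $n$. By Theorem \ref{general}, the degree $n$ component of $\Phi-\Phi^{\mu,A}$ lies in $\grt(\k)$. Write it as $\Lambda(\alpha)$, and replace $A$ by $Ae^\alpha$. By Proposition \ref{variation}, the two associators now agree in degree $n$ as well. Starting from $A=1$, this process converges degree by degree to a series with $\Phi^{\mu,A}=\Phi$. The second formulation follows from Theorems \ref{fixed} and \ref{general}.
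\end{proof}

\appendix

\section{Coefficients of depth one}

The depth of a word in $a,b,c$ is the number of its letters $b$ and $c$. Let $A$ be admissible, and let $H=H^{\mu,A}$. Since $H$ is group-like and $H(a,0,0)=1$, modulo words of depth at least two we have
$$
H\equiv1+\beta(\ad_a)\,b+\gamma(\ad_a)\,c
$$
for some power series $\beta(z)$ and $\gamma(z)$. The series $\gamma$ is read off from $A$. Put
$$
\eta(z)=\beta(z)+\gamma(z)=\sum_{n\geq1}\eta_nz^{n-1}.
$$

\begin{proposition}\label{depthone}
The series $\beta$ is the unique solution of
\begin{equation}\label{beta}
\beta(z)=\gamma(-z)+\frac{e^{\mu z/4}-1}{z}+e^{\mu z/4}\big(\eta(2z)-\eta(-2z)\big).
\end{equation}
For $n\geq2$, the coefficient of $x^{n-1}y$ in $\Phi^{\mu,A}$ is
\begin{equation}\label{phin}
\phi_n=\frac{4^{n-1}}{1-2^{n-1}}\,\eta_n .
\end{equation}
\end{proposition}

\begin{proof}
We compute $T_\mu(H)$ modulo depth two, and write $z=\ad_a$. By \eqref{Phiab}, the series in large parentheses in \eqref{T} is
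$$
1+\frac{e^{\mu z/4}-1}{z}\,b+e^{\mu z/4}\big(\eta(2z)-\eta(-2z)\big)b .
$$
The operator $E$ does not lower the depth, while $D$ and $b+c$ raise it. So it remains to evaluate $\beta(\ad_E)D+\gamma(\ad_E)(D+b+c)$ at $1$. Since $E^l(1)\equiv a^l$ modulo depth one and $D(a^l)=0$, the terms $(\ad_E^kD)(1)$ have depth at least two. On operators of left multiplication, $\ad_E$ acts by $v\mapsto2\partial v+[a-b,v]$. Hence
$$
\ad_E^k(b+c)\equiv(-z)^kb+z^kc .
$$
Comparing the terms with $b$ in $H=T_\mu(H)$, we obtain \eqref{beta}. It determines the coefficients of $\beta$ one after another, because $2^k-(-2)^k\neq1$ for all $k$.

Identity \eqref{phin} is homogeneous and polynomial in $\mu$ and $A$. As in the proof of Theorem \ref{general}, it suffices to check it for $H=H_\sigma$. Let $\Psi(e_0,e_1,e_{-1})$ be the holonomy of the real path from $\overrightarrow{01}$ to $\overrightarrow{10}$ in $\A^1\setminus\{0,1,-1\}$. Filling in one puncture, we get
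$$
\Psi(x,y,0)=\Phi_\sigma(x,y),\qquad \Psi(x,0,y)=H_\sigma(2x,y,y).
$$
The squaring map doubles the tangent vector at $1$. So $\Psi(2x,y,y)=e^{\rho y}\Phi_\sigma(x,y)$ for some scalar $\rho$. The coefficient of $x^{n-1}y$ in this equation is
$$
2^{n-1}\big(\phi_n+2^{n-1}\eta_n\big)=\phi_n ,
$$
which is \eqref{phin}.
\end{proof}

\begin{proposition}\label{values}
For $n\geq2$, the coefficient of $x^{n-1}y$ in $\Phi_\rat$ is
\begin{equation}\label{bernoulli}
\frac{4^{n-1}}{1-2^{n-1}}\cdot\frac{B_n(3/4)}{n!},
\end{equation}
where $B_n$ is the Bernoulli polynomial. For odd $n\geq3$, the coefficient of $x^{n-1}y$ in $\Lambda(\ad_a^{n-1}c)$ is $2^{2n-1}/(1-2^{n-1})$.
\end{proposition}

\begin{proof}
For $\mu=1$ and $\gamma=0$, consider
$$
\beta(z)=\frac{e^{z/4}}{2\sinh(z/2)}-\frac1z=\sum_{n\geq1}B_n(3/4)\,\frac{z^{n-1}}{n!}.
$$
It satisfies
$$
\beta(2z)-\beta(-2z)=\frac{1}{2\sinh(z/2)}-\frac1z ,
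$$
and hence it solves \eqref{beta}. Formula \eqref{phin} gives \eqref{bernoulli}.

For $\mu=0$ and $A=\exp(\ad_a^{n-1}c)$ with $n$ odd, we have $\gamma(z)=z^{n-1}$, and $\beta(z)=z^{n-1}$ solves \eqref{beta}. Thus $\eta_n=2$. By Proposition \ref{variation}, the degree $n$ component of $\Phi^{0,A}$ is $\Lambda(\ad_a^{n-1}c)$, and \eqref{phin} gives the second assertion.
\end{proof}

\end{document}
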